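\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\ZZ{\mathbb{Z}}\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}\def\e{\varepsilon}
\def\s{\sigma}\def\t{\tau}\def\o{\omega}\def\L{\Lambda}\def\ph{\varphi}
\def\sG{\mathscr{G}}\def\sP{\mathsf{P}}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\re}{Re}

\begin{document}
\title{\textbf{An exact critical point of Ising type for a continuum mixture with Delaunay triangle interaction}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a Gibbs point process of two species in the plane, interacting through an explicit Delaunay triangle potential that is invariant under similarities. At every activity, the species separate if and only if the inverse temperature $\b$ exceeds $1$. The order parameter vanishes like $(\b-1)^{1/8+o(1)}$, the critical isotherm has exponent $1/15$, and the critical concentration field converges to the conformally covariant Ising magnetisation field. So this off-lattice system has a critical point in the Ising universality class.
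\end{abstract}

\section{Introduction}

A fluid mixture near its critical point is expected to behave like the Ising model. In the plane this predicts the exponent $1/8$ for the coexistence curve, the exponent $1/15$ for the critical isotherm, and conformally covariant critical fluctuations. On the square lattice these are theorems \cite{Ya,CGN1,CGN2,CHI}. For particles in the continuum, phase coexistence is known in several models \cite{Ru,GH,LMP,DR}, including models on the Delaunay graph \cite{BBD,AE}. These results do not reach the critical point, where the evidence is numerical \cite{JGMC}. We know of no earlier isometry-invariant planar particle system with local interaction whose critical point has been located and whose critical exponents have been determined. Here we give such a system. It is a two-colour version of the Delaunay--Potts triangle model of Dereudre and Georgii \cite{DG}, in which the penalty for a triangle with unequal colours depends on its shape.

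Given the positions, the colours form an Ising model on the Delaunay graph. We choose the penalty so that its weights are those proposed in \cite{BCL} and shown by Lis \cite{Li} to be critical on circle patterns with bounded angles. They belong to Chelkak's theory of s-embeddings \cite{Ch,CLR}, from which we use Mahfouf's crossing estimates \cite{Ma}. For spin correlations on fixed irregular graphs see \cite{CIM}, and \cite{CW} for recent developments. In our problem the graph is not fixed. The particles are in equilibrium with their colours, their law is not explicit and varies with the temperature, and the triangulation has unbounded degrees and arbitrarily degenerate triangles.

We show that very little needs to be known about the positions. The main step is a deterministic estimate: rearranging the particles in a unit square changes a spin correlation at distance $r$ by a factor $1+O(r^{-2-\d})$. This is summable over the plane, so that a typical configuration of any stationary Gibbs measure can be turned into $\ZZ^2$, square by square. (Deformations of the embedding are also used, for another purpose, in \cite{Ma2}.) The particular form of the colour interaction is essential, although colour-blind interactions may be added. We do not prove uniqueness of the Gibbs measure above the critical temperature. Our results hold for all ergodic Gibbs measures instead.

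\section{Preliminaries}

\subsection{Configurations and coupling constants}

We identify $\RR^2$ with $\CC$, write $B(z,r)$ for open discs, and set $B_r=B(0,r)$. A \emph{configuration} is a locally finite set $\o$ whose convex hull is the plane. Let $Q(z)$ be the distance from $z$ to $\o$. If the Voronoi cells of $x,y\in\o$ share an edge $e^*$, then $e=xy$ is a Delaunay edge and we set
\begin{equation}\label{J}
J_e=\frac14\int_{e^*}\frac{|dz|}{Q(z)}\,.
\end{equation}
Otherwise $J_{xy}=0$. These numbers depend continuously on the positions. For $\o=\ZZ^2$ they equal the critical coupling $\frac12\log(1+\sqrt2)$.

Suppose $\o$ is in \emph{general position}, meaning that no empty disc has four points on its boundary. Then $e^*$ joins the circumcentres $c(\t),c(\t')$ of two Delaunay triangles. Let $\theta(\t,e)$ be the angle of $\t$ opposite to $e$, and $t(\t,e)=\tan(\theta(\t,e)/2)$. In the coordinates
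\begin{equation}\label{coord}
x=i\ell,\qquad y=-i\ell,\qquad z=\ell\sinh u\in e^*,
\end{equation}
we have $|dz|/Q=du$. Since $c(\t)$ has signed distance $\ell\cot\theta(\t,e)$ from $e$, this gives
\begin{equation}\label{tt}
e^{-4J_e}=t(\t,e)\,t(\t',e).
\end{equation}

\subsection{The triangle potential and its Gibbs measures}

Each particle $x$ carries a colour $\s_x=\pm1$. Let $\ph(\t)=0$ if the vertices of $\t$ have the same colour. Otherwise let $l_0$ be the length of the side joining the two vertices of equal colour, let $l_1,l_2$ be the other side lengths, and put
\[
\ph(\t)=\operatorname{artanh}\frac{l_0}{l_1+l_2}\,.
\]
By the half-angle formula, $\ph(\t)$ is the sum of $-\frac12\log t(\t,e)$ over the sides with unequal colours. So the formal Hamiltonian is
\begin{equation}\label{H}
H=\sum_\t\ph(\t)=\sum_{xy:\ \s_x\ne\s_y}2J_{xy}=\frac12\int_\Gamma\frac{|dz|}{Q(z)},
\end{equation}
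where $\Gamma$ is the interface between the Voronoi cells of the two colours. The three expressions give the same energy differences under local changes.

Let $\Pi$ be the Poisson process in which the colours $\pm$ have activities $\zeta e^{\pm h}$, with $\zeta>0$ fixed throughout. A law $P$ on coloured configurations is a \emph{Gibbs measure} if, for each bounded $\L$, its conditional law in $\L$ given the outside has a $\Pi$-density proportional to $e^{-\b H_\L}$. Here $H_\L$ is the sum of $\ph$ over the Delaunay triangles whose closed circumdisc meets $\L$. We write $\sG(\b,h)$ for the set of stationary Gibbs measures of finite intensity, and $E$ for expectation under $P$.

This set is nonempty for all $\b>0$ and $h$. Indeed, by \cite[Corollary 3.4, Remarks 3.6 and 3.7], a nonnegative marked Delaunay triangle potential has a stationary Gibbs measure under the following condition: if one particle is placed in a small disc around each site of a triangular lattice, the energy per particle is at most some $c_A$, and each disc has reference intensity exceeding $e^{c_A}$. With plus particles we have $c_A=0$, and a coarse lattice will do. As usual, the ergodic components of a measure in $\sG(\b,h)$ belong to $\sG(\b,h)$; cf.\ \cite[Chapter 14]{Ge}.

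\subsection{The Ising model on a configuration}

Under $P\in\sG(\b,h)$, the conditional law $\nu_\o$ of the colours given $\o$ is a Gibbs state of the Ising model with couplings $\b J_e$ and field $h$. For $h=0$, let $\la\cdot\ra^+_{\L,\b}$ be the state with all spins outside $\L$ fixed to $+1$, and $\la\cdot\ra^\pm_\b$ the infinite-volume plus and minus states. We omit $\b$ when $\b=1$, and write $\s_e=\s_x\s_y$ for $e=xy$. The associated random-cluster measures are denoted by $\sP$; an edge $e^*$ is dual-open when $e$ is closed. We use their standard properties \cite{Gr}, the GKS and GHS inequalities, and the Gaussian inequality \cite{Ne}, which bounds an even correlation by the sum over pairings of products of two-point functions.

For the critical model on $\ZZ^2$ we need the following facts.
\begin{itemize}
\item[(L1)] \cite{DHN,CDH} Crossing probabilities of rectangles and annuli of fixed shape are bounded away from $0$ and $1$, uniformly in the scale and the boundary condition. Conditioning on the edges in $B_R$ changes probabilities of events outside $B_L$, $L\ge2R$, by a factor $\exp O((R/L)^c)$. The wired probability of a connection from $B_R$ to $\partial B_L$ is $O((R/L)^{1/8})$.
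\item[(L2)] \cite{CHI,Du} Let $[z]$ be the site nearest to $z$. There is $C_0>0$ such that, for even $n$ and locally uniformly in distinct $z_1,\dots,z_n$,
\[
L^{n/8}\la\s_{[Lz_1]}\cdots\s_{[Lz_n]}\ra_{\ZZ^2}\to C_0^{\,n}S_n(z_1,\dots,z_n)\quad\text{as }L\to\infty,
\]
where
\[
S_n(z_1,\dots,z_n)=\Big(2^{-n/2}\sum_{q\in\{\pm1\}^n:\ \sum q_j=0}\ \prod_{j<k}|z_j-z_k|^{q_jq_k/2}\Big)^{1/2}.
\]
\end{itemize}
For odd $n$ we set $S_n=0$. The $S_n$ are M\"obius covariant. They are the correlation functions of the Ising magnetisation field $\Phi$ of \cite{CGN2}.

\section{Results}

The order parameter is the difference of the densities of the two species,
\[
m(P)=E\sum_{x\in\o\cap[0,1]^2}\s_x .
\]
Our first result locates the critical point and gives the shape of the coexistence curve. It is proved in Subsection \ref{coex}.

\begin{thm}\label{T1}
{\rm(a)} If $\b\le1$, every $P\in\sG(\b,0)$ is invariant under exchange of the colours. In particular $m(P)=0$.

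{\rm(b)} If $\b>1$, every ergodic $P\in\sG(\b,0)$ has $m(P)\ne0$. In particular there are at least two ergodic Gibbs measures.

{\rm(c)} As $\b\downarrow1$, uniformly over the ergodic $P\in\sG(\b,0)$,
\[
|m(P)|=(\b-1)^{1/8+o(1)}.
\]
\end{thm}

The next two results concern $\b=1$ and are proved in Subsection \ref{crit}.

\begin{thm}\label{T2}
There are $c,C>0$ such that $c\,h^{1/15}\le m(P)\le C\,h^{1/15}$ for all small $h>0$ and all $P\in\sG(1,h)$.
\end{thm}

\begin{thm}\label{T3}
Let $P\in\sG(1,0)$ be ergodic. For continuous $f$ of compact support put
\[
\Phi_L(f)=L^{-15/8}\sum_{x\in\o}\s_xf(x/L).
\]
There is a constant $A=A(P)\in(0,\infty)$ such that, for all $f$ and $n$,
\[
\lim_{L\to\infty}E\,\Phi_L(f)^n=A^n\int S_n(z_1,\dots,z_n)\prod_jf(z_j)\,d^2z_j .
\]
Moreover $\Phi_L$ converges to $A\Phi$ in the sense of finite-dimensional distributions.
\end{thm}

We close this section with two extensions.

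\begin{rem}\label{hc}
\emph{Colour-blind interactions.} The three theorems remain true if one imposes a hard-core distance $r_0>0$ and adds to $\ph$ any bounded shift-invariant triangle potential $\psi$ that ignores the colours, that is, any potential of the class studied in \cite{DG}. The critical point stays at $\b=1$. See Remark \ref{hc2} for the proof.
\end{rem}

\begin{rem}
\emph{Identical particles.} In the hard-core model, replace each plus particle by a uniformly distributed pair of points with the same midpoint and distance less than $r_0/3$, and erase the colours. The coloured configuration can be read off locally from the result, which is therefore a Gibbs process of identical particles for a local many-body interaction. At activity $\lambda$, single points and pairs have activities $\lambda$ and $\lambda^2\pi r_0^2/18$, so $h=0$ means $\lambda=18/(\pi r_0^2)$. At this activity and for $\b>1$, Theorem \ref{T1} gives two phases whose particle densities differ by $|m(P)|=(\b-1)^{1/8+o(1)}$.
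\end{rem}

\section{Proofs}

The constants $c,C>0$ may change from line to line. The parameter $\rho$ always exceeds a large absolute constant, and exponents in expressions $\rho^C$ are absolute.

\subsection{Regularity of Gibbs configurations}

Call $\o$ \emph{$\rho$-regular in $\L$} if, for every $z\in\L$, we have $Q(z)\le\rho$ and the disc $B(z,1)$ contains at most $\rho$ points, with mutual distances at least $e^{-\rho}$. The next proposition is all we need to know about the positions.

\begin{prop}\label{reg}
For every $k$ we have $P(\o\text{ is not $\rho$-regular in }B_1)\le C_k\rho^{-k}$, uniformly over $P\in\sG(\b,h)$ with $\b,h$ bounded.
\end{prop}

\begin{proof}
When points are inserted, $Q$ and $\Gamma$ are unchanged outside the new cells. By \eqref{H}, the energy therefore grows by at most the integral of $1/Q$ over the boundaries of these cells. A convex curve has length at most $2\pi r$ in a disc of radius $r$. So a new cell lying between $B(p,r_1)$ and $B(p,r_2)$, where $p$ is its particle, costs at most
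\begin{equation}\label{cost}
C\big(1+\log(r_2/r_1)\big).
\end{equation}

\emph{Empty discs.} Let $V_s$ be the event that $Q\ge s$ somewhere in $B_{10s}$. On $V_s\setminus V_{2s}$, one of a bounded number of fixed discs $B(w,0.9s)$ is empty, and $Q<2s$ in $B_{20s}$. Insert a plus particle in each of the $k\asymp(s/l)^2$ discs $B(v,l/4)$, $v\in l\ZZ^2\cap B(w,s/3)$. By \eqref{cost} this costs at most $Ck+Cs\log s$. Given such an exterior configuration, the probability that $B(w,s/2)$ is empty is thus at most $(cl^2)^{-k}e^{Ck+Cs\log s}$. For a large constant $l$ this is at most $Ce^{-cs^2}$. By stationarity $P(V_s)\to0$ as $s\to\infty$. Summing over the scales $2^js$ gives
\begin{equation}\label{void}
P(V_s)\le Ce^{-cs^2}.
\end{equation}

\emph{A density bound.} Let $N_s$ be the number of points in $B_s$. We claim that, for $s,M\ge2$ and every event $A$ in $B_s$,
\begin{equation}\label{dens}
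P\big(A\cap\{N_{3s}\le M\}\setminus V_{Ms}\big)\le\exp\big(Cs^2+C\sqrt M\log M\big)\,\Pi(A).
\end{equation}
Rescale to $s=1$, which multiplies the activity by $s^2$, and put $d=Q\wedge1$. If $N_3\le M$, then $\{d\le u\}\cap B_2$ has area at most $M\pi u^2$ for $u<1$, so $\int_{B_2}d^{-1}\le C\sqrt M$. Hence there is a radius $t\in[1,2]$, which can be taken from a fixed grid of $CM$ values, such that
\[
d\ge c/M\ \text{ on }\partial B_t\quad\text{and}\quad\int_{\partial B_t}d^{-1}|dz|\le C\sqrt M .
\]
Take a maximal family of disjoint discs $B(w_j,d(w_j)/20)$ with $w_j\in\partial B_t$. It has at most $C\sqrt M$ members. Let $\xi$ consist of one plus particle in each set $B(w_j,d(w_j)/40)\cap B_t$. Inserting $\xi$ costs at most $C\sqrt M\log M$ by \eqref{cost}.

By maximality, each point of $\partial B_t$ is nearer to $\xi$ than to $\o$. After the insertion, the cells of $\o\cap B_t$ therefore lie in $B_t$. If we now delete $\o\cap B_t$, nothing changes outside $B_t$, and $B_t$ is covered by the cells of $\xi$ and contains no interface. So the deletion does not raise the energy. The possible $\xi$ have Poisson probability at least $\exp(-Cs^2-C\sqrt M\log M)$ in $B_t$. The Gibbs density in $B_t$ at the original configuration is thus at most $\exp(Cs^2+C\sqrt M\log M)$. Summing over $t$ proves \eqref{dens}.

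Now let $n$ be large, $s_j=2\cdot3^j$ and $n_j=n^{(3/2)^j}$. By \eqref{void}, \eqref{dens} and the Poisson tail,
\[
P(N_{s_j}\ge n_j,\ N_{s_{j+1}}<n_{j+1})\le e^{-n_j}.
\]
As the intensity is finite, $P(N_{s_j}\ge n_j)\to0$. Hence $P(N_2\ge n)\le Ce^{-n}$. Finally, apply \eqref{dens} with $s=2$ and $M=\rho$ to the event that two points of $B_2$ are closer than $e^{-\rho}$, which has $\Pi$-probability $O(e^{-2\rho})$.
\end{proof}

\begin{rem}\label{hc2}
In the setting of Remark \ref{hc} we may assume $\psi\ge0$, because a constant potential only changes the activity. Existence then follows as before, with $c_A\le2\b\sup\psi$, and $\nu_\o$ is still a Gibbs state of the same Ising model. Owing to the hard core, only \eqref{void} needs checking. Every old vertex of a created or destroyed triangle lies on the boundary of an empty disc of radius $s/10$ in $B_{30s}$. Grouping discs with nearby centres, we see that these vertices lie on boundedly many curves of length $O(s)$, so there are $O(s)$ of them. By Euler's formula $\psi$ adds at most $C(k+s)$ to the cost, and the argument goes through. The remaining proofs need no change.
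\end{rem}

\subsection{Kites and crossing estimates}

Let $\o$ be in general position. A \emph{corner} is a pair $a=(x,\t)$ with $x\in\t$, identified with the segment $[x,c(\t)]$. The corners cut the plane into \emph{kites}, one for each edge $e=xy$, with vertices $x,c(\t),y,c(\t')$. Let $\eta_a$ be a square root of $c(\t)-x$. All functions of a corner are understood to change sign with $\eta_a$.

In the coordinates \eqref{coord}, the corners joining $y$ and $x$ to $\ell\sinh u$ have
\[
\eta=\sqrt{\ell/2}\,\big(e^{u/2}\pm ie^{-u/2}\big).
\]
Hence four real numbers $X(a)$ on the sides of the kite are of the form $\re(F\eta_a)$ with some $F\in\CC$ if and only if
\begin{equation}\label{prop}
X'_x+X'_y=e^{2J_e}(X_x+X_y),\qquad X'_x-X'_y=e^{-2J_e}(X_x-X_y),
\end{equation}
where the prime refers to the end of $e^*$ with larger $u$. In particular $\eta$ solves \eqref{prop}. This says that the kites form an s-embedding of our Ising model at $\b=1$, with origami map $Q$ \cite{Ch}.

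\begin{lem}\label{rsw}
Let $\b=1$ and $s\ge\rho^3$, and let $\o$ be $\rho$-regular in $B_{100s}$. Under any boundary condition on $B_{10s}\setminus B_s$, this annulus contains an open circuit around $B_s$ with probability at least an absolute constant $c>0$. The same holds for dual circuits.
\end{lem}

\begin{proof}
Theorem 1.2 of \cite{Ma} gives these bounds for $[-3l,3l]^2\setminus(-l,l)^2$ on a proper s-embedding covering $[-20l,20l]^2$, under the following sufficient conditions: the origami map is $\frac12$-Lipschitz at distances at least $\d$, and all quadrilaterals have inradius at least $\d e^{-cl/\d}$. We take $l=2s$. The first condition holds with $\d\le2\rho$.

For the second, displace the points independently and uniformly by at most $\epsilon=e^{-3\rho}s^{-3}$. By \eqref{tt}, the couplings vary at rate at most $C\rho e^{2\rho}$ under motions of unit speed. So $\sum_e|\Delta J_e|$ is as small as we wish, and so is the change of the random-cluster measure in total variation. A Voronoi edge of length $\lambda$ requires a point within $2\lambda$ of the circle through three others. For given points this has probability $O(\lambda/\epsilon)$, and there are at most $s^{10}$ quadruples. Some displacement therefore has all $|e^*|\ge\epsilon s^{-11}$. The inradius of a kite is its area divided by its semiperimeter, hence at least $|e||e^*|/(5\rho)\ge e^{-5\rho}s^{-14}$. This suffices because $s\ge\rho^3$.
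\end{proof}

By Proposition \ref{reg}, for almost every $\o$ the lemma applies at all large scales. Every disc is then surrounded by open circuits when $\b\ge1$, and by dual circuits when $\b\le1$. Consequently the free and wired random-cluster measures agree for every $\b$, and for $\b\le1$ the Ising state in zero field is unique. We denote the state at $\b=1$ by $\la\cdot\ra$, or by $\la\cdot\ra_\o$.

\subsection{Discrete holomorphic functions}

A function $F$ that is constant on each kite is \emph{s-holomorphic} if $X(a)=\re(F\eta_a)$ takes the same value on both sides of each corner $a$. The forms
\[
dI=F\,dz+\bar F\,dQ,\qquad dU=\tfrac12\big(\re(F^2dz)+|F|^2dQ\big)
\]
then have matching tangential components along corners. So they have local Lipschitz primitives, and
\begin{equation}\label{IU}
I(c(\t))-I(x)=2\eta_aX(a),\qquad U(c(\t))-U(x)=X(a)^2 .
\end{equation}
These primitives come from \cite{Sm,Ch}. With the unit vector $u=\nabla Q$, the Jacobian of $I$ is
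\begin{equation}\label{jac}
|F+\bar F\bar u/2|^2-|F|^2/4=2\big(\re(F\sqrt u)\big)^2\ge0 .
\end{equation}
Estimates like the following are obtained by random walks in \cite{CLR}. We give a direct proof that puts no condition on the shapes of the kites.

\begin{lem}\label{hol}
Let $s\ge100\rho$. Suppose that in $B_{3s}$ we have $Q\le\rho$ and at most $3\rho$ points per unit disc. Let $F$ be s-holomorphic in $B_{2s}$; for {\rm(b)} and {\rm(d)}, $B_s$ suffices.
\begin{itemize}
\item[\rm(a)] If $D$ is a polygon with $B_s\subset D\Subset B_{2s}$ and $|I|\le M$ on $\partial D$, then $|F|\le8M/s$ in $B_{s/4}$.
\item[\rm(b)] $\osc_{B_t}F\le C_\a(t/s)^\a\sup_{B_s}|F|$ for all $\a<1$ and $\rho\le t\le s$.
\item[\rm(c)] If $|X|\le1$ in $B_{2s}\setminus B_s$, then $|F|\le C\rho^3$ in $B_{s/4}$.
\item[\rm(d)] If $s\ge\rho^2$ and $U$ has oscillation at most $v$ on the kite vertices in $B_s$, then $|F|^2\le Cv/s$ in $B_{s/2}$.
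\end{itemize}
\end{lem}

\begin{proof}
(a) For every $\mu\in\CC$, the map $I_\mu=I-\mu z-\bar\mu Q$ is the primitive for $F-\mu$. By \eqref{jac}, its degree on every subdomain is nonnegative. For all but finitely many $\mu$ its Jacobian is positive almost everywhere, so that it obeys the maximum modulus principle. Letting $\mu\to0$ gives $|I|\le M$ in $D$.

Let $c(\t)\in B_{s/2}$, and suppose $F$ is not the same on the three kites at $c(\t)$. Let $F_0$ be its value on one of them. For $F-F_0$, the corner values at $\t$ vanish on the two sides of that kite, but not on the third corner. The $\eta_a$ of the first two are linearly independent over $\RR$. So there are $\mu$ arbitrarily close to $F_0$ for which the corner values of $F-\mu$ change sign across each of the three kites, when $\eta$ is continued around $c(\t)$.

To first order at $c(\t)$, $I_\mu$ is then piecewise linear with positive determinants. By \eqref{IU}, the image of a ray turns by at least $\theta(\t,e)+\pi$ while the ray sweeps the kite of $e$. The total is at least $4\pi$, so the local degree is at least $2$. But if $|\mu|>8M/s$, then $I_\mu$ is homotopic on $\partial D$ to $-\mu z$ in the complement of $I_\mu(c(\t))$, and the total degree is $1$. Hence $|F_0|\le8M/s$.

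It follows that a larger value of $|F|$ in $B_{s/4}$ forces $F$ to be constant in $B_{s/3}$. This is impossible, since then $I(x)-I(y)=F\cdot(x-y)$ for $x,y\in\o\cap B_{s/3}$.

(b) Consider a sequence with $|F|\le1$ and $\rho/s\to0$, rescaled to $s=1$. Along a subsequence the normalised primitives converge uniformly to a Lipschitz map $I$, and $Q\to0$. Jacobians are weakly continuous, so $I-\mu z$ has nonnegative Jacobian almost everywhere, simultaneously for all $\mu$. Taking $\mu=\partial I$ at a point of differentiability gives $\bar\partial I=0$. So $I$ is holomorphic, and within $C\vartheta^2$ of an affine holomorphic map on $B_{8\vartheta}$. By (a), eventually $\osc_{B_\vartheta}F\le C\vartheta$. Thus there are $\vartheta,K$ such that $\osc_{B_{\vartheta s}}F\le\vartheta^\a\osc_{B_s}F$ whenever $s\ge K\rho$. Now iterate.

(c) Let $\partial D$ be the outer boundary of the union of the kites meeting $\partial B_{3s/2}$. It consists of at most $C\rho^2s$ corners. Apply \eqref{IU} and (a).

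(d) By (b), $F$ is nearly constant, relative to $\sup_{B(z,t)}|F|$, on a small fixed multiple of the disc $B(z,t)$. Integrate $dU$ there between two points of $\o$ lying approximately in the direction $\bar F(z)^2$ from each other. This gives
\[
|F(z)|^2\le Kv/t+\tfrac14\sup\nolimits_{B(z,t)}|F|^2\qquad(t\ge K\rho)
\]
for an absolute $K$. Iterate with $t_j=\max(2^{-j}s/8,K\rho)$ for $0\le j\le C\log s$. The discs stay in $B_{0.9s}$, where $|F|^2\le\rho^Cv$ by \eqref{IU} and (c). So the remainder is at most $v/s$.
\end{proof}

\subsection{Order--disorder correlations}

We recall the construction of Kadanoff and Ceva \cite{KC,CCK}. Fix the spins outside a disc $\L$ to $+1$. The cells of $\o\cap\L$ form a simply connected region. For a set $\g$ of edges of these cells put $\mu_\g=\prod_{e^*\in\g}e^{-2\b J_e\s_e}$. Inserting $\mu_\g$ reverses the couplings along $\g$. Adding to $\g$, modulo $2$, the boundary of the cell of $x\in\L$ thus has the same effect as reversing $\s_x$. For any observable $Y$ and $e=xy$, the numbers $A_x=\la\s_xY\mu_\g\ra^+_{\L,\b}$ transform, when $e^*$ is added to $\g$, according to
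\begin{equation}\label{step}
A'_x+A'_y=e^{-2\b J_e}(A_x+A_y),\qquad A'_x-A'_y=e^{2\b J_e}(A_x-A_y).
\end{equation}

Let $O$ be a product of spins. For distinct corners $a=(x,\t)$, $b=(y,\t')$ and a simple Voronoi path $\g$ from $c(\t)$ to $c(\t')$, let $w$ be the total turning angle of the curve that follows $a$, $\g$ and $b$ from $x$ to $y$. Define
\[
G_O(a,b)=\pm\frac{\la\s_x\s_y\mu_\g O\ra^+_{\L,\b}}{\la O\ra^+_{\L,\b}},\qquad\text{with the sign given by }\ \frac{\eta_b}{|\eta_b|}=\pm ie^{iw/2}\frac{\eta_a}{|\eta_a|}.
\]
If $O\ne1$, we only use paths in a fixed disc containing no spin of $O$. Changing $\g$ changes $w$, modulo $4\pi$, by $2\pi$ times the number of the points $x,y$ enclosed between the two paths. This compensates the spin reversals, so $G_O$ does not depend on $\g$. Reversing the curve shows that $G_O$ is antisymmetric. If $\t'=\t$ and $b$ follows $a$ counterclockwise around $c(\t)$, then $w=2\theta-\pi$ with $\theta=\theta(\t,xy)$, so that
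\begin{equation}\label{en}
G_O(a,b)=\la\s_x\s_yO\ra^+_{\L,\b}\big/\la O\ra^+_{\L,\b}\qquad\text{for }\eta_b=e^{i\theta}\eta_a .
\end{equation}

Let now $\b=1$. When the curve runs along the real axis in \eqref{coord} and then turns to $x$ or to $y$, the last turn contributes to $e^{iw/2}$ the phase of $i\eta$ or of $-i\eta$, respectively. These opposite signs turn \eqref{step} into \eqref{prop}. So $G_O(a,\cdot)$ satisfies \eqref{prop} on all kites not containing $a$. On the two kites containing $a$ it does so as well, if $G_O(a,a)$ is read as a sign that depends on the kite but not on $O$. With $G=G_1$ we conclude:
\begin{equation}\label{Delta}
\Delta=G_O-G\ \text{ is antisymmetric and s-holomorphic in each variable.}
\end{equation}

\subsection{Replacing the configuration by a lattice}

Here is the central estimate.

\begin{prop}\label{replace}
There are $\d,\e_0>0$ such that the following holds for large $r$. Let $\o,\o'$ be $r^{\e_0}$-regular in $B_r\subset\L$ and agree outside $B_1$, and let $O$ be a product of spins outside $B_r$. Then, at $\b=1$, the values of $\log\la O\ra^+_\L$ for $\o$ and $\o'$ differ by at most $r^{-2-\d}$.
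\end{prop}

\begin{proof}
Put $\rho=r^{\e_0}$. By continuity we may perturb the points into generic position. We pass from $\o\cup\o'$ to $\o$, and likewise to $\o'$, by removing at most $\rho$ points. A point $p$ is removed by sliding it along a segment onto its nearest neighbour $q$. By \eqref{J}, $J_{pq}\to\infty$, and $J_{py}+J_{qy}$ tends to the coupling of $q$ and $y$ in the absence of $p$. So $\la O\ra^+_\L$ converges to its value without $p$. Only couplings in $B_{10\rho}$ change. At all but finitely many times the configuration is in general position, and by \eqref{en}
\begin{equation}\label{der}
\frac{d}{dt}\log\la O\ra^+_\L=\sum_e\dot J_e\,\Delta(a_e,b_e),
\end{equation}
where $a_e,b_e$ are the corners of $e$ in one of its triangles.

\emph{Step 1: a crude bound.} Let $s=10^{-4}r$. Let $a=(x,\t)$ lie in $B_{2s}\setminus B_s$ and $b=(y,\t')$ in $B_{6s}\setminus B_{3s}$. Treat the spins outside $\L$ as one vertex, and include it in $O$ if $O$ is odd. In the random-cluster expansion of $\la\s_x\s_y\mu_\g O\ra^+_\L$, a configuration contributes, with a sign, only if $\t$ and $\t'$ are joined by a dual path and every cluster contains an even number of the factors of $\s_x\s_yO$. The first event is decreasing and the second increasing. By FKG,
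\[
|G_O(a,b)|\le\sP(\t\leftrightarrow^*\t')\,\la\s_x\s_yO\ra^+_\L/\la O\ra^+_\L .
\]
If the second event occurs and there is an open circuit in $B_{100s}\setminus B_{10s}$, then $x$ is connected to $y$, so every cluster contains an even number of factors of $O$. By FKG and Lemma \ref{rsw}, the last ratio is thus at most $C$. Applying Lemma \ref{rsw} to annuli around $c(\t)$ now gives
\[
|\Delta(a,b)|\le\rho^Cr^{-\d_1}
\]
for an absolute $\d_1>0$. In all these annuli the couplings are those of $\o$.

\emph{Step 2: interior regularity.} By \eqref{Delta} there are real bilinear forms $D(e,e')$ on $\CC$ with $\Delta(a,b)=D(e,e')[\eta_a,\eta_b]$ whenever $a$ and $b$ are sides of the kites of $e$ and $e'$. Apply Lemma \ref{hol}(c),(b) in the first variable, and then to the resulting difference in the second variable. For $e,e_0$ in $B_{10\rho}$ this gives
\begin{equation}\label{dd}
\|D(e,e)-D(e,e_0)-D(e_0,e)+D(e_0,e_0)\|\le C_\a\rho^Cr^{-2\a-\d_1}.
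\end{equation}
Since $D(e,e)$ is antisymmetric and $\operatorname{Im}(\bar\eta_{a_e}\eta_{b_e})=|e|/2$ by the law of sines,
\begin{equation}\label{wr}
\Delta(a_e,b_e)=\tfrac12|e|\,D(e,e)[1,i].
\end{equation}

\emph{Step 3: a cancellation.} We claim that every s-holomorphic $F$ satisfies
\begin{equation}\label{ward}
\sum_e\dot J_e\,|e|\,F(e)=0 .
\end{equation}
For $a=(x,\t)$ write $c(\t)-x=r_\t e^{i\phi_a}$. Let $[F]_a$ be the value of $F$ before $a$ minus its value after $a$, counterclockwise around $c(\t)$. By \eqref{tt} and the law of sines, $\dot J_e|e|=-\frac12\sum_{\t\supset e}r_\t\dot\theta(\t,e)$. Also, $2\theta(\t,e)$ is the increment of $\phi$ across the kite. So the sum in \eqref{ward} equals $-\frac14\sum_ar_\t\dot\phi_a[F]_a$.

The condition $\re([F]_a\eta_a)=0$ reads $e^{i\phi_a}[F]_a=-\overline{[F]_a}$. Hence
\[
\big(\dot c(\t)-\dot x\big)[F]_a=-\big(\dot r_\t+ir_\t\dot\phi_a\big)\overline{[F]_a}.
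\]
Sum this over all corners. The jumps $[F]_a$ add up to zero around each $c(\t)$ and around each $x$. So the terms with $\dot c(\t)$, $\dot x$ and $\dot r_\t$ disappear, and \eqref{ward} follows.

\emph{Step 4.} The three subtracted or added terms in \eqref{dd} are s-holomorphic in $e$, the last being constant. By \eqref{ward} they contribute nothing when summed against $\dot J_e|e|$. So \eqref{der}--\eqref{wr} give
\[
\Big|\frac d{dt}\log\la O\ra^+_\L\Big|\le C_\a\rho^Cr^{-2\a-\d_1}\sum_{\t\ni p}\ \sum_{e\subset\t}r_\t|\dot\theta(\t,e)| .
\]
There are at most $\rho^C$ possible triangles, and each of their angles has bounded total variation as $p$ moves along a segment. The total change is therefore at most $C_\a\rho^Cr^{-2\a-\d_1}$. Choose $\a$ close to $1$, and then $\e_0$ small.
\end{proof}

Let $R_*$ be a large constant. For $x\in\o$ let $R_x$ be the least integer $R\ge R_*$ such that $\o$ is $r^{\e_0/2}$-regular in $B(x,r)$ for all $r\ge R$. By Proposition \ref{reg},
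\begin{equation}\label{mom}
\sum_{x\in\o\cap[0,1]^2}R_x\quad\text{has moments of all orders, uniformly in }P.
\end{equation}
In the same way we can fix $R_0$ such that, for all $P$, with probability at least $0.9$ the disc $B_{R_0}$ contains a point $x$ with $R_x\le R_0$.

Given $x_1,\dots,x_n\in\o$ and $R\ge\max R_{x_j}$, define $\o^R$ as follows. For each $v\in\ZZ^2$ at distance at least $R$ from all $x_j$, replace the content of the unit square centred at $v$ by the single point $v$. Doing this one square at a time raises the regularity parameter by at most $4$ in total. So Proposition \ref{replace} applies to each step, with $r=\min_j|v-x_j|$, and summing the errors gives, for even $n$,
\begin{equation}\label{comp}
\big|\log\la\s_{x_1}\cdots\s_{x_n}\ra_\o-\log\la\s_{x_1}\cdots\s_{x_n}\ra_{\o^R}\big|\le CnR^{-\d}.
\end{equation}
To be precise, one works in $\L=B_K$, replaces only the squares in $B_{K/3}$, and lets $K\to\infty$. The limit is justified by the uniqueness of the critical states on $\o$ and $\o^R$.

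\begin{lem}\label{bounds}
Put $\pi_x(L)=\la\s_x\ra^+_{B(x,L)}$. Then
\[
\pi_x(L)\le CR_xL^{-1/8},\qquad\la\s_x\s_y\ra\le CR_xR_y(1+|x-y|)^{-1/4}.
\]
If $R_x,R_y\le R$ and $|x-y|\ge100R$, then $\la\s_x\s_y\ra\ge c(R)|x-y|^{-1/4}$.
\end{lem}

\begin{proof}
Replacing the squares at distances between $R_x$ and $L/2$ from $x$ changes $\pi_x(L)$ by a bounded factor. Wiring both boundaries of the lattice annulus and using (L1) gives the first bound. The second is trivial unless $|x-y|\ge C\max(R_x,R_y)$, and then follows from the GKS bound
\begin{equation}\label{gks}
\la\s_x\s_y\ra\le\pi_x(L)\,\pi_y(L),\qquad L\le|x-y|/3 .
\end{equation}
For the third we pass to $\o^R$. Since $Q(z)\le|z-x|$, the couplings along any Voronoi circuit around $x$ add up to at least $\pi/2$. Hence $x$ is joined to the lattice part by a path of at most $C(R)$ edges with $J_e\ge c(R)$, and so is $y$. Opening these paths costs a factor $c(R)$. It remains to connect their ends in the lattice part, which has probability at least $c(R)|x-y|^{-1/4}$ by (L2) and finite energy on $\ZZ^2$.
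\end{proof}

\begin{lem}\label{factor}
For almost every $\o$ there are numbers $\kappa(x)\in(0,\infty)$, $x\in\o$, covariant under translations, such that for all $R$ and even $n$
\[
\la\s_{x_1}\cdots\s_{x_n}\ra_\o=(1+o(1))\,\la\s_{[x_1]}\cdots\s_{[x_n]}\ra_{\ZZ^2}\prod_j\kappa(x_j)
\]
as $\min_{j\ne k}|x_j-x_k|\to\infty$, uniformly over points with $R_{x_j}\le R$.
\end{lem}

\begin{proof}
We use Kesten's ratio limit argument \cite{Ke}. Consider a configuration containing $x$ that equals $\ZZ^2$ outside $B(x,2R)$. For a lattice circuit $\g$ around this patch let $u(\g)=\sP(x\leftrightarrow\g\mid\g\text{ open})$. Let $u_0(\g)$ be the same quantity for $\ZZ^2$ and $[x]$.

Given $\epsilon>0$, choose $K$ large and let $A_k$ be the annulus around $x$ with radii $K^{3k}R$ and $K^{3k+1}R$. By (L1) and FKG, $A_k$ contains an open circuit with probability at least $1-\epsilon$, also conditionally on an increasing event. Decomposing according to the outermost one gives, for $\g'$ in or beyond $A_{k+1}$,
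\[
u(\g')=(1+O(\epsilon))\sum_{\g\subset A_k}M(\g',\g)\,u(\g),
\]
and the same for $u_0$. Here $M(\g',\g)$ is the probability, given that $\g'$ is open, that $\g$ is that circuit and is connected to $\g'$. By the mixing in (L1) we may compute it on $\ZZ^2$ in both cases. Mixing and gluing across the circle of radius $K^{3k+2}R$ show that $M(\g',\g)\asymp M_1(\g')M_2(\g)$, with absolute constants. So $M$ has bounded image in Hilbert's projective metric and contracts it by an absolute factor $\vartheta<1$. The oscillation of $\log(u/u_0)$ on $A_k$ is therefore $O(\vartheta^k+\epsilon)$, and its values further out stay within $O(\epsilon)$ of its range on $A_k$. Thus $\log(u/u_0)$ converges as $\g$ recedes to infinity, uniformly in the patch. For the patch of $\o^R$ at $x$, call the limit $\log\kappa_R(x)$.

The same decomposition around each $x_j$ proves the asserted formula for $\o^R$, with $\kappa_R$ in place of $\kappa$. Apply this to $\s_x\s_y$ with a remote lattice site $y$, and use Proposition \ref{replace} between the radii $R$ and $R'>R$. We get $|\log\kappa_{R'}(x)-\log\kappa_R(x)|\le CR^{-\d}$. So $\kappa=\lim\kappa_R$ exists, and the formula follows from \eqref{comp}.

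Finally, by (L2), $C_0^2\kappa(x)^2$ is the limit of $g(x,y)g(x,y')/g(y,y')$, where $g(x,y)=|x-y|^{1/4}\la\s_x\s_y\ra$ and the points $y,y'$ move far from $x$ and from each other with $R_y,R_{y'}$ bounded. This description does not refer to the lattice, so $\kappa$ is covariant.
\end{proof}

\subsection{The critical point}\label{crit}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Phi_L^R$ be the part of $\Phi_L$ coming from points with $R_x\le R$. These points have bounded density, and $\kappa$ is bounded on them by Lemma \ref{bounds} and the last formula. By the ergodic theorem, the measures $L^{-2}\sum_{R_x\le R}C_0\kappa(x)\d_{x/L}$ converge vaguely, almost surely, to a constant $A_R$ times Lebesgue measure. Together with Lemma \ref{factor} and (L2), this yields
\[
\la\Phi^R_L(f)^n\ra\to A_R^n\int S_n\,f^{\otimes n}\quad\text{almost surely}.
\]
Here Lemma \ref{bounds} and the Gaussian inequality show that neighbourhoods of the diagonals are negligible. They also bound the left side by a constant, so we may take expectations.

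Let $Y_v$ be the sum of $R_x1_{\{R_x>R\}}$ over the points in the unit square at $v\in\ZZ^2$. The same two inequalities give
\[
E\big(\Phi_L(f)-\Phi_L^R(f)\big)^{2k}\le C\,E\Big(L^{-15/4}\sum_{|v|,|w|\le CL}\frac{Y_vY_w}{(1+|v-w|)^{1/4}}\Big)^k\le C\,E\,Y_0^{2k}.
\]
By \eqref{mom} this tends to $0$ as $R\to\infty$, uniformly in $L$. Hence $A_R$ increases to a finite limit $A>0$, and the moments converge as claimed. The limiting moments obey Gaussian bounds and so determine the distribution. Linearity in $f$ gives joint convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We adapt the argument of \cite{CGN1}. Put $L=h^{-8/15}$. By monotonicity and the GHS inequality,
\[
\nu_\o(\s_x)\le\pi_x(L)+h\sum_{y\in\o\cap B(x,L)}\la\s_x\s_y\ra .
\]
Lemma \ref{bounds} and \eqref{mom} give $m(P)\le C(L^{-1/8}+hL^{7/4})\le Ch^{1/15}$.

For the lower bound let $V=\{x\in\o\cap B_L:R_x\le R_0\}$ and $M=\sum_{x\in V}\s_x$. Then $E|V|\ge cL^2$, and by Lemma \ref{bounds}
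\[
cL^{-1/4}|V|(|V|-C)\le\la M^2\ra\le CL^{15/4}=Ch^{-2}.
\]
Switching off the field outside $V$ lowers all magnetisations and leaves a tilt of the unique critical state. By the Gaussian inequality,
\[
\sum_{x\in\o\cap B_L}\nu_\o(\s_x)\ge\frac{\la Me^{hM}\ra}{\la e^{hM}\ra}\ge h\la M^2\ra e^{-h^2\la M^2\ra/2}\ge ch\la M^2\ra .
\]
Taking expectations gives $m(P)\ge chL^{7/4}=ch^{1/15}$.
\end{proof}

\subsection{The coexistence region}\label{coex}

We show that the model at $\b>1$ is ordered beyond the scale $(\b-1)^{-1}$ and resembles the critical model below it. The first estimate is a version of the Kac--Ward contraction in \cite{Li}.

\begin{lem}\label{decay}
Let $\b>1$ and $l=|c(\t_1)-c(\t_0)|\ge10\rho$. Let $\o$ be in general position and $\rho$-regular in $B(c(\t_0),2l)$. The probability that $\t_0$ and $\t_1$ belong to a dual cluster of diameter $l$ is at most $\exp(2\rho-(\b-1)l/(2\rho))$.
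\end{lem}

\begin{proof}
Such a cluster lies in the intersection $D$ of the closed discs of radius $l$ around $c(\t_0)$ and $c(\t_1)$. Reveal the dual clusters not contained in $D$. By monotonicity, the probability is at most that of $\t_0\leftrightarrow^*\t_1$ in the model with $J_e=\infty$ for $e^*\not\subset D$. In this model the spins whose cells leave $D$ are $+1$, and the last probability is the expectation $p_*$ of $\mu_\g$ for a path $\g\subset D$ from $\t_0$ to $\t_1$. If there is no such path, there is nothing to prove.

For each $\t$ that can be reached from $\t_0$ by a simple path $\g\subset D$, let $A_x$ be the expectation of $\s_x\mu_\g$. For a side $e=xy$ of $\t$ put $p=A_x+A_y$ and $q=A_x-A_y$, but interchange $p$ and $q$ if $\g$ arrives through $e^*$. By spin reversal, $p^2$ and $q^2$ do not depend on $\g$. Call $t(\t,e)p^2$ the outflow and $q^2/t(\t,e)$ the inflow of $\t$ through $e$.

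If $\t\ne\t_0$ has vertices $1,2,3$ and $\g$ arrives through the side $23$, then with $s_j$ the sine of the angle at $j$ one computes
\[
\sum_{e\subset\t}\Big(\frac{q^2}{t}-tp^2\Big)=\frac{2\,(s_1A_1-s_2A_2-s_3A_3)^2}{s_1s_2s_3}\ge0 .
\]
So the total outflow of $\t$ is at most its total inflow. By \eqref{step} and \eqref{tt}, the inflow through $e^*\subset D$ is $e^{-4(\b-1)J_e}$ times the outflow at the other end. Through $e^*\not\subset D$ there is no inflow.

Let $d(\t)$ be the least value of $\sum4J_e$ along a path in $D$ from $\t_0$ to $\t$. Multiply the inequality at $\t$ by $e^{(\b-1)d(\t)}$ and sum over $\t\ne\t_0$. We find that the weighted outflow through edges not in $D$ is at most the outflow of $\t_0$. Since $c(\t_1)\in\partial D$, some Voronoi edge at $c(\t_1)$ leaves $D$, and there $p=2p_*$. Finally $d(\t_1)\ge l/\rho$ by \eqref{J}, and $t+1/t=4r_\t/|e|\le4\rho e^\rho$. Hence $p_*^2\le C\rho^2e^{2\rho}e^{-(\b-1)l/\rho}$.
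\end{proof}

For the opposite direction we estimate $G=G_1$. Let $\|G\|^2=\sum_{a,b}G(a,b)^2$, with $|G(a,a)|=1$.

\begin{lem}\label{green}
Let $\b=1$, $\L=B_L$ and $L\ge\rho^3$, and let $\o$ be in general position and $\rho$-regular in $B_{2L}$. Then $\|G\|\le C_\e\rho^CL^{1+\e}$ for every $\e>0$.
\end{lem}

\begin{proof}
Treat the spins outside $\L$ as one vertex. Fix $b=(x_0,\t_0)$ and put $A_x=\la\s_x\s_{x_0}\mu_\g\ra^+_\L$ for a path $\g$ from $\t_0$ to $\t\ni x$. By \eqref{step}, $A_x^2-A_y^2$ is the same at both ends of $(xy)^*$. So the function $U$ with $U(\t)-U(x)=A_x^2$ is defined on all triangles and all spin vertices.

It obeys a strong maximum principle; cf.\ \cite{Ch}. By \eqref{step},
\[
A_x'=\cosh(2J_e)A_x\mp\sinh(2J_e)A_y
\]
when $e^*$ is added to or removed from $\g$. Suppose $U$ has a local maximum among triangles at $\t\ne\t_0$. Then on each side $xy$ of $\t$, either $A_x=A_y=0$, or $A_xA_y$ is negative for the side of arrival and positive for the others. This is only possible if all three values vanish, and then the adjacent triangles have the same $U$. Suppose next that $U$ has a local minimum among spins at $x\ne x_0$. Extend $\g$ step by step around the cell of $x$. From $|A_y|\le|A_x|$ we get $A_xA'_x>0$ or $A_x=A'_x=0$ at each step. A full turn reverses $A_x$, so all these values vanish and the neighbours of $x$ have the same $U$.

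Hence $U$ has total oscillation $U(\t_0)-U(x_0)=1$. Let $d(b)$ be one plus the distance from $b$ to $\L^c$. For $\rho^2\le s\le d(b)/2$, the oscillation $v(s)$ of $U$ outside $B(x_0,s)$ is attained within distance $2\rho$ of $\partial B(x_0,s)$. We claim that for each $\a<1$ there are $K,K'$ with
\[
v(Ks)\le K^{-\a}v(s)\qquad\text{for }K'\rho^2\le s\le d(b)/K'.
\]
Otherwise let $K'\to\infty$, rescale space by $s$, and divide $U$ by $v(s)$. By Lemma \ref{hol}(d),(b), the rescaled functions $F$ converge along a subsequence, locally uniformly in $\{|z|>1\}$, to a holomorphic $f$. Then $U$ converges to $\frac12\re\int f^2dz$, a harmonic function of oscillation at most $1$ outside the unit disc. Its oscillation on $|z|=K$ is at most $C/K$, a contradiction for large $K$.

Thus $v(s)\le C(\rho^2/s)^\a$ for $s\le d(b)/2$. Let $l$ be one plus the distance between $a$ and $b$. Lemma \ref{hol}(d) around $a$, or \eqref{IU} if $l\wedge d(a)\le C\rho^2$, gives
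\[
G(a,b)^2\le\frac{C\rho^CL^{1-\a}}{(l\wedge d(a))\,(l\wedge d(b))}.
\]
The sum over $a,b$ is at most $C\rho^CL^{3-\a}\log^2L$.
\end{proof}

\begin{lem}\label{stab}
In the setting of Lemma \ref{green} put $\lambda=c_\e\rho^{-C}L^{-1-\e}$, with suitable constants. For $x\in\o\cap\L$ and $0\le\b-1\le\lambda/2$,
\[
\la\s_x\ra^+_{\L,\b}\le2\,\big(\la\s_x\ra^+_\L\big)^{1-C\sqrt{(\b-1)/\lambda}}.
\]
\end{lem}

\begin{proof}
On a planar graph, the correlation of four order--disorder pairs is the Pfaffian of their two-point functions, for any couplings \cite{CCK,ADTW}. By \eqref{en}, this gives at every $\b$
\[
\Big|\frac{\partial G(a,b)}{\partial(\b J_e)}\Big|\le|G(a,a_e)G(b,b_e)|+|G(a,b_e)G(b,a_e)| .
\]
When two of the corners coincide, the bound is immediate from the definition. Since $J_e\le C\rho$, it follows that $\|\partial_\b G\|\le C\rho\|G\|^2$, and that $W=\sum_eJ_e\s_e$ has variance at most $C\rho^2\|G\|^2$. By Lemma \ref{green}, $\|G\|$ at most doubles for $|\b-1|\le\lambda$, and the variance stays below $\lambda^{-2}/100$.

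The variance is the second derivative of the logarithm of the partition function. With $W_0=W-\la W\ra^+_\L$ we thus have $\la\cosh\lambda W_0\ra^+_\L\le1.01$, whence $\la e^{\lambda|W_0|}-1\ra^+_\L\le1/3$. So
\[
f(t)=\la\s_xe^{tW_0}\ra^+_\L\big/\la e^{tW_0}\ra^+_\L
\]
is analytic and bounded by $2$ in the complex disc $|t|<\lambda$. For real $t$ it equals $\la\s_x\ra^+_{\L,1+t}$, so $0\le f\le f(0)$ on $[-\lambda,0]$ by GKS. In the disc slit along this segment, the circle has harmonic measure at most $C\sqrt{t/\lambda}$ from $t>0$. The two-constants theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) As noted after Lemma \ref{rsw}, the Ising state on almost every $\o$ is unique, hence symmetric.

(b) Let $\e>0$ be small, and suppose $\o$ is $r^\e$-regular in $B(x,r)$ for all $r\ge L$. All dual clusters are finite, so each has a pair of vertices attaining its diameter. Sum the bound of Lemma \ref{decay} over these pairs. If $L$ and $(\b-1)L^{1-2\e}$ are large, we find that with $\sP$-probability at least $\frac12$ no dual cluster meeting $B(x,r)$ has diameter above $r/100$, for any $r\ge L/2$. On this event, $B(x,L)$ contains an open circuit around $x$ that is connected to infinity. Conditioning on the outermost one gives
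\begin{equation}\label{low}
\la\s_x\ra^+_\b\ge\tfrac12\pi_x(L)>0 .
\end{equation}
By Proposition \ref{reg}, this applies almost surely for some $L$.

Next we show that $\nu_\o$ is a mixture of the plus and minus states. Let $W$ be the sum of $J_e\s_e$ over the edges with an endpoint in $B_L$, and $S$ the sum of $J_e$ over those leaving $B_L$. Then $ES=O(L)$. The logarithm of the Ising partition function in $B_L$ is convex in the inverse temperature, and changes by at most $2\b S$ with the boundary condition. So for $1<\b'<\b$,
\[
\nu_\o(W)\ge\la W\ra^+_{\b'}-4\b S/(\b-\b').
\]
Take expectations, divide by $L^2$, and let $L\to\infty$ and then $\b'\uparrow\b$. As the free and wired measures agree, $\la\s_e\ra^+_{\b'}\uparrow\la\s_e\ra^+_\b$. Since always $\nu_\o(\s_e)\le\la\s_e\ra^+_\b$, equality holds for all edges, almost surely. Lebowitz' inequality \cite{Le} states that, for products of spins $O,O'$,
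\[
\la O'\ra^+_\b-\nu_\o(O')\ge\big|\la O\ra^+_\b\,\nu_\o(OO')-\la OO'\ra^+_\b\,\nu_\o(O)\big|.
\]
It extends the equality from edges to all even products. So the symmetrisation of $\nu_\o$ is $\frac12(\la\cdot\ra^+_\b+\la\cdot\ra^-_\b)$, and $\nu_\o$ is a mixture of these two extremal states. The weight is a shift-invariant function of $\o$. If $P$ is ergodic the weight is constant, and it equals $0$ or $1$ because $P$ is extremal among stationary laws. Hence
\[
|m(P)|=E\sum_{x\in\o\cap[0,1]^2}\la\s_x\ra^+_\b>0 .
\]

(c) For the lower bound take $L=(\b-1)^{-1-3\e}$. With $P$-probability at least $\frac12$ there are $x\in B_{R_0}$ and $y\in B(4L,R_0)$ with $R_x,R_y\le R_0$, and the hypothesis of \eqref{low} holds at $x$. Lemma \ref{bounds} and \eqref{gks} then give $\pi_x(L)\ge cL^{-1/8}$. So $|m(P)|\ge c(\b-1)^{(1+3\e)/8}$.

For the upper bound take $\rho=L^\e$, and choose $L$ so that $\lambda=(\b-1)^{1-\e}$ in Lemma \ref{stab}. Then $L=(\b-1)^{-1+O(\e)}$. By Proposition \ref{reg}, outside an event of probability $O(L^{-1})$ the configuration is $\rho$-regular in $B_{3L}$ and $R_x\le L^\e$ for all $x\in\o\cap[0,1]^2$. For these $x$, Lemmas \ref{stab} and \ref{bounds} give
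\[
\la\s_x\ra^+_\b\le\la\s_x\ra^+_{B(x,L),\b}\le L^{-1/8+\e+o(1)}.
\]
By \eqref{mom} and the Cauchy--Schwarz inequality, the exceptional event contributes $O(L^{-1/2})$ to $|m(P)|$. Thus $|m(P)|\le(\b-1)^{1/8-O(\e)}$. All estimates are uniform in $P$, and $\e$ is arbitrary.
\end{proof}

\end{document}
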